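\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Real}{\mathbb R}
\newcommand{\field}{\mathbb F}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Prob}{\mathsf P}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title{Faster Algorithms for Klee's Measure Problem in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Klee's measure problem asks for the volume of the union of $n$ axis-parallel boxes in $\Real^d$. The best known exponent for this problem has been $d/2$ since the work of Overmars and Yap (FOCS 1988), and it has been open whether algebraic methods can lower it in any dimension. We show that they can. There is an absolute constant $\delta>0$ such that, in every sufficiently large fixed dimension, the problem can be solved deterministically in time $O(n^{(1/2-\delta)d})$. This improves the $O(n^{d/2})$-time algorithm by Chan (FOCS 2013).

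We obtain a bound of the same form for the depth of an arrangement of boxes. Our methods also find a zero-weight or minimum-weight $k$-clique in an $h$-uniform hypergraph in expected time $O(n^{k-\epsilon})$ for all $k>h\ge 2$, extending recent results for $h=2$ and for $k>2h$.
\end{abstract}

\section{Introduction}

\paragraph{Background.}
Computing the volume of a union of $n$ axis-parallel boxes in $\Real^d$ is one of the oldest problems in computational geometry. Klee~\cite{Klee} raised it in 1977 for intervals. Bentley solved the planar case in time $O(n\log n)$, and van Leeuwen and Wood~\cite{LW} obtained $O(n^{d-1})$ for $d\ge3$. In 1988 Overmars and Yap~\cite{OY} reduced the running time to $O(n^{d/2}\log n)$. Chan~\cite{Chan10,Chan13} later removed the logarithm, and saved further logarithmic factors for integer coordinates. Smaller exponents are known for special shapes such as cubes and orthants~\cite{Bringmann,Chan13}. For general boxes, to our knowledge, the exponent $d/2$ has not been improved for any $d\ge3$.

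Several results have suggested that this exponent might be optimal. Chan~\cite{Chan10} reduced the search for a $d$-clique in a graph with $\sqrt n$ vertices to Klee's measure problem, so a smaller exponent yields a clique algorithm that beats exhaustive search. Such algorithms exist, thanks to fast matrix multiplication, but no way of applying matrix multiplication to general unions of boxes was found. K\"unnemann~\cite{Kunnemann} proved that the exponent $3/2$ is optimal for $d=3$ under the $3$-uniform hyperclique hypothesis~\cite{LVW}. Gorbachev and K\"unnemann~\cite{GK} asked whether the tight bound extends to $d\ge4$, and under the same hypothesis obtained lower bounds with exponent $d/3+\Omega(\sqrt d)$.

The hyperclique hypothesis was refuted very recently, by Chan, Itakura, Ma and Yu~\cite{CIMY} for $3$-uniform hypergraphs, and by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW} and by Fischer~\cite{Fischer} for every uniformity. This removes the lower bounds. It does not by itself give an algorithm, since the reductions go from hypercliques to boxes.

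\paragraph{Short description of the approach by Overmars and Yap.}
The axes are cut one after the other, each into $O(r)$ pieces. The cuts can be placed so that each of the $O(r^d)$ resulting cells has at most $n/r^2$ boxes with boundaries in any two given directions. For $r\approx\sqrt n$ only slabs are left, and the uncovered volume of a cell is a product of $d$ lengths. The exponent $d/2$ counts these cells. An algorithm with a smaller exponent must therefore obtain the sum of these products without looking at most of them.

\paragraph{Statement of our results and discussion.}
Our main result is the following theorem. Throughout the paper $d$ is fixed, and constant factors may depend on it.

\begin{theorem}\label{th_main}
There exist absolute constants $\delta>0$ and $c$ such that, for every $d$, the volume of the union of $n$ axis-parallel boxes in $\Real^d$ can be computed deterministically on a real RAM in time $O(n^{(1/2-\delta)d+c})$.
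\end{theorem}

For $d\ge 2c/\delta$ the running time is $O(n^{(1/2-\delta/2)d})$. Thus the exponent $d/2$ is not optimal in large dimensions, and the saving in the exponent grows linearly with~$d$. The constants given by our proof are effective but extremely poor. In particular, we obtain no improvement in small dimensions, and the case $d=3$ remains open.

The problem can be reduced to weighted counts of $d$-cliques (this is what Proposition~\ref{prop_planar} does), so Theorem~\ref{th_main} would also follow from an algorithm for such counts with exponent $(1/2-\Omega(1))d$. Clique algorithms are currently improving quickly (see the references in~\cite{JMN}), but we know of no such algorithm. Our proof does not provide one, as it relies on the adjacency matrices being described by few rectangles.

\subsection{Applications}\label{sub_appl}

\paragraph{Depth and maximum-weight boxes.}
Given weighted boxes, the \emph{depth} of a point is the total weight of the boxes containing it. The maximum depth can be found in time $O(n^{d/2})$, and slightly faster by logarithmic factors~\cite{Chan13}. In the \emph{maximum-weight box} problem we are given $n$ weighted points and look for a box containing the largest total weight. This can be done in time $O(n^d)$~\cite{BCNP}. We lower both exponents when the weights are small, which covers the unweighted depth problem and the weights $\pm1$ of discrepancy problems.

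\begin{theorem}\label{th_depth}
There exist absolute constants $\delta>0$ and $c$ such that, for integer weights of absolute value at most $n$, the maximum depth in $\Real^d$ can be computed in time $O(n^{(1/2-\delta)d+c})$, and the maximum weight of a box in $\Real^d$ in time $O(n^{(1-2\delta)d+c})$.
\end{theorem}

\paragraph{Weighted hypercliques.}
A $k$-clique of an $h$-uniform hypergraph is a set of $k$ vertices all of whose $h$-subsets are edges. Its weight is the sum of the weights of these edges. For $h=2$, Alman and Vassilevska Williams~\cite{AV} recently showed how to find cliques of zero or minimum weight polynomially faster than by exhaustive search. For $h\ge3$, the reduction of Abboud, Bringmann, Dell and Nederlof~\cite{ABDN} removes the weights but doubles the uniformity, so the new hyperclique algorithms cover the range $k>2h$ (see~\cite{Fischer}). Our algebraic algorithm covers the remaining range $h<k\le 2h$ as well.

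\begin{theorem}\label{th_hyper}
For all $k>h\ge2$ there exists $\epsilon>0$ with the following property. Given an $h$-uniform hypergraph on $n$ vertices with integer edge weights of absolute value $n^{O(1)}$, a Las Vegas algorithm finds a $k$-clique of prescribed weight, or one of minimum weight, in expected time $O(n^{k-\epsilon})$, or reports that there is none.
\end{theorem}

\subsection{Overview of our techniques and organization of the paper}\label{sub_overview}
We write $[n]$ for $\{1,\ldots,n\}$ and $\ip{z,w}$ for $\sum_j z_jw_j$.

\paragraph{Two orders of multiplication.}
Suppose that a long vector has to be multiplied by a matrix whose entries are bilinear in two arrays $z$ and $w$, each of length $M$. If the matrix factors as $U(w)P(z)$, we can apply $z$ first and $w$ second. If it factors as $Q(z)V(w)$, we can use the other order. In both cases the relevant cost is the length of the intermediate vector. For the scalar matrix $\ip{z,w}I_K$ either order needs length $KM$. We show that, for some $K$ polynomial in $M$, this matrix is the \emph{sum} of two matrices, one for each order, that need only length $O(KM^\epsilon)$. The summation index is then almost free.

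\paragraph{Overview of our techniques.}
Our approach is related to the main idea of Le Gall's algorithm for rectangular matrix multiplication~\cite{LeGall}. Three components of his construction yield tensors that are unbalanced in three different directions. He does not summarize each of them by a symmetric value. He keeps track of their shapes and evaluates only their tensor product, in which the imbalances complement each other. Our first step resembles this analysis, and our second borrows from it.

First, we write a small matrix $\ip{z,w}I$ as a sum of few parts. Relative to the size of the matrix, the two costs of a part are about $\rho$ and $1/\rho$, where $\rho$ varies widely from part to part. Knowing only that each part has a cheap order would be useless in a tensor power, because all the factors of a term have to be applied in the same order. We therefore keep both costs and choose the order once for the whole term. Parts of opposite shapes compensate each other, and one of the two orders is always cheap.

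Second, the identity obtained needs a coordinate on which neither $z$ nor $w$ depends, whereas in our application $z$ depends on everything. As in~\cite{LeGall}, we view three inner products along the sides of a triangle as a matrix product and extract a large diagonal from it. This gives an identity in which only $w$ has to ignore a coordinate. By induction, we then multiply quickly by entrywise products of several matrices, each of which ignores some coordinate.

For Klee's measure problem we stop cutting when each cell still has $b$ rectangles for each pair of axes, where $b$ is a small power of $n$. The classical method would spend $b^{d/2}$ more steps on each cell. We split the axes into two groups of size $\ell$ and a small group of size $k$. The two large groups supply vectors of length about $b^\ell$, and the rectangles supply the matrix between them. The cuts are arranged so that this matrix is an entrywise product of the required kind. The small group is processed on a coarser grid, which makes its data constant over many cells, and it becomes the almost free summation index. The cost per cell drops from $b^{\ell+k/2}$ to about $b^{\ell+k/4}$.

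Several ingredients come from elsewhere. Hrube\v s~\cite{Hrubes} used tensor products of anticommuting matrices to obtain polynomial savings in sum-of-squares identities and noncommutative circuits. Our parts are differences of decompositions at consecutive scales, as in the fundamental lemma of real interpolation~\cite{BL}; interpolation has recently been applied to tensors by Vrana and Zuiddam~\cite{VZ}. The diagonal is the Ruzsa--Szemer\'edi configuration~\cite{RS}, an exact counterpart of the degeneration by Strassen~\cite{Strassen} used in~\cite{LeGall}. The cutting lemma and the removal of slabs are from~\cite{OY,Chan13}. Finally, Theorem~\ref{th_prod} below implies the unweighted hyperclique results of~\cite{ALPPW,CIMY,Fischer}. We claim no credit for that consequence, and our algebraic tools may overlap with intermediate steps of those papers. What we need here is the quantitative form, in which the exponent of the overhead is arbitrarily small.

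\paragraph{Organization of the paper.}
Section~\ref{sec_prelim} collects definitions and the two known results on which we rely. Section~\ref{sec_basic} constructs the matrix identity. Section~\ref{sec_boxes} describes the partitioning of boxes. Section~\ref{sec_prod} turns the identity into an algorithm for entrywise products, and Section~\ref{sec_klee} applies it to boxes. The parameters are chosen, and the three theorems are proved, in Section~\ref{sec_param}.

\section{Preliminaries}\label{sec_prelim}
Running times count operations on integers of $O(\log n)$ bits and on elements of a field $\field$. Each of our algorithms uses finitely many rational constants. It can therefore be run over $\field=\Real$, and over any prime field whose characteristic exceeds a suitable constant.

\subsection{Rectangular matrix multiplication}
Let $\omega(1,1,\kappa)$ be the exponent, over $\mathbb Q$, of the product of a $G\times G$ matrix by a $G\times G^\kappa$ matrix.

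\begin{theorem}[\cite{LR}]\label{th_LR}
The quantity $\omega(1,1,\kappa)-\kappa$ tends to $1$ as $\kappa$ tends to infinity.
\end{theorem}

The explicit bound $\omega(1,1,\kappa)\le\kappa+1+1/(4\kappa)$, for $\kappa\ge1/2$, has recently been obtained (see~\cite{ABZ}), but the classical statement is enough for us. Splitting the second matrix into blocks of $G^\kappa$ columns gives the form that we will use.

\begin{proposition}\label{prop_rect}
For every $\epsilon>0$ there exists an integer $\kappa\ge3$ such that, whenever $H\ge G^\kappa$, a $G\times G$ matrix can be multiplied by a $G\times H$ matrix in time $O(HG^{1+\epsilon})$.
\end{proposition}

\subsection{Bilinear matrices and their widths}
A \emph{bilinear matrix} of size $K$ on $M$ variables is a matrix $T=\sum_{i,j\in[M]}z_iw_jT_{ij}$, where the $T_{ij}$ are $K\times K$ integer matrices. The tensor product of $T$ and $T'$ is the bilinear matrix whose variables are indexed by pairs and whose coefficients are $(T\otimes T')_{(i,i'),(j,j')}=T_{ij}\otimes T'_{i'j'}$.

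\begin{definition}
The width $W_z(T)$ is the least $G$ such that $T=U(w)P(z)$, where $U$ is a $K\times G$ matrix of integer linear forms in $w$ and $P$ is a $G\times K$ matrix of integer linear forms in $z$. The width $W_w(T)$ is defined in the same way from factorizations $T=Q(z)V(w)$.
\end{definition}

In terms of coefficients, the two kinds of factorization read $T_{ij}=U_jP_i$ and $T_{ij}=Q_iV_j$. Concatenating factorizations, or taking their Kronecker products, shows that each width $W$ satisfies
\begin{equation}\label{eq_width}
W(T\pm T')\le W(T)+W(T'),\qquad W(T\otimes T')\le W(T)\,W(T').
\end{equation}
Similarly, the Kronecker product with a constant identity matrix $I_k$ multiplies the widths by at most $k$. All these operations are explicit.

\subsection{Salem--Spencer sets}
\begin{theorem}[\cite{SS}]\label{th_SS}
For every $\epsilon>0$ and every integer $K\ge1$, one can construct in time polynomial in $K$ a set $\Gamma\subseteq[K]$ of size $\Omega(K^{1-\epsilon})$ in which $g'+g''=2g$ holds only if $g=g'=g''$.
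\end{theorem}

\section{The Basic Construction}\label{sec_basic}
In this section we construct the identity behind our algorithm. We begin with a decomposition of constant size, then analyze its tensor powers, and finally extract a diagonal.

\subsection{The unbalanced parts}
Fix an integer $t\ge2$ and put $q=2^t$. For $0\le k\le q$, let $\Lambda_k$ be the free $\Int$-module whose basis consists of the $k$-subsets of $[q]$, and put $\Lambda_{-1}=\Lambda_{q+1}=0$. The map $\partial_i^+$ sends a set $X$ to $(-1)^{|\{a\in X\,:\,a<i\}|}(X\cup\{i\})$ if $i\notin X$, and to zero otherwise. Let $\partial_i^-$ be its transpose. These are the usual operators of the exterior algebra, and
$$
\partial_j^-\partial_i^++\partial_i^+\partial_j^-=\begin{cases}I&\text{if } i=j,\\0&\text{if } i\ne j.\end{cases}
$$
Indeed, for $i=j$ one term fixes $X$ and the other kills it. For $i\ne j$ the two terms either both vanish on $X$ or give the same set with opposite signs.

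Define two bilinear matrices acting on $\Lambda_k$:
$$
A_k=\sum_{i,j}z_iw_j\,\partial_j^-\partial_i^+,\qquad B_k=\sum_{i,j}z_iw_j\,\partial_i^+\partial_j^-.
$$
We have $A_k+B_k=\ip{z,w}I$, $B_0=0$ and $A_q=0$. The first matrix factors through $\Lambda_{k+1}$ and the second through $\Lambda_{k-1}$, so that
\begin{equation}\label{eq_AB}
W_z(A_k)\le\binom qk\frac{q-k}{k+1},\qquad W_w(B_k)\le\binom qk\frac{k}{q-k+1}.
\end{equation}

\begin{proposition}\label{prop_parts}
There exist an integer $K_0\ge q$ and bilinear matrices $T_1,\ldots,T_{2t}$ of size $K_0$ on $q$ variables such that $\sum_aT_a=\ip{z,w}I_{K_0}$ and $W_z(T_a)\,W_w(T_a)\le16K_0^2$ for every $a$.
\end{proposition}
\begin{proof}
Put $k_0=0$, $k_a=2^{a-1}$ for $1\le a\le t$, and $k_a=q-k_{2t-a}$ for $t<a\le2t$. This sequence increases from $0$ to $q$. For $1\le a\le2t$ it satisfies
\begin{equation}\label{eq_ratio}
k_a\le2(k_{a-1}+1),\qquad q-k_{a-1}\le2(q-k_a+1).
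\end{equation}
The first inequality is clear for $a\le t$, and for $a>t$ it follows from $k_{a-1}\ge q/2$. The second follows from the first by symmetry.

Consider the module $\Lambda_{k_0}\otimes\cdots\otimes\Lambda_{k_{2t}}$, and let $K_0$ be its rank. Let $\hat A_a$ and $\hat B_a$ act as $A_{k_a}$ and $B_{k_a}$ on the factor with index $a$, and as the identity on the other factors. Since $\hat A_a+\hat B_a=\ip{z,w}I$ for every $a$, we can define
$$
T_a=\hat A_{a-1}-\hat A_a=\hat B_a-\hat B_{a-1}.
$$
The sum of these matrices is $\hat A_0-\hat A_{2t}=\ip{z,w}I$. We bound $W_z(T_a)$ using the first expression and $W_w(T_a)$ using the second. The fraction $(q-k)/(k+1)$ decreases with $k$ and the fraction $k/(q-k+1)$ increases, so (\ref{eq_width}) and (\ref{eq_AB}) give
$$
W_z(T_a)\le2K_0\,\frac{q-k_{a-1}}{k_{a-1}+1},\qquad W_w(T_a)\le2K_0\,\frac{k_a}{q-k_a+1}.
$$
By (\ref{eq_ratio}), the product of these bounds is at most $16K_0^2$.
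\end{proof}

\subsection{Tensor powers}
\begin{proposition}\label{prop_power}
For every $\epsilon>0$ there exists a constant $C$ with the following property. For every $M\ge2$ one can compute, in time $O(M^C)$, integers $4\le K\le G\le M^C$ with $G=O(KM^\epsilon)$ and an identity
$$
\ip{z,w}I_K=U(w)P(z)+Q(z)V(w)
$$
on $M$ variables, in which both products have inner dimension $G$.
\end{proposition}
\begin{proof}
Choose $t$ such that $\log_2(8t)\le\epsilon t$. Put $N=\lceil\log_qM\rceil$ and $K=K_0^N$. The $N$-th tensor power of the decomposition in Proposition~\ref{prop_parts} is
$$
\ip{z,w}I_K=\sum_{a_1,\ldots,a_N}T_{a_1}\otimes\cdots\otimes T_{a_N},
$$
on $q^N\ge M$ variables. By (\ref{eq_width}), the two widths of each term have product at most $(16K_0^2)^N$. Hence one of them is at most $4^NK$. We collect in one sum the terms for which this holds for $W_z$, and in a second sum all the other terms. There are $(2t)^N$ terms, so the first sum has $W_z\le G$ and the second has $W_w\le G$, where $G=(8t)^NK\le8tKM^\epsilon$. We pad the factorizations with zeros and set the surplus variables to zero. All sizes, and the time of the construction, are $2^{O(N)}=M^{O(1)}$.
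\end{proof}

\subsection{Extracting a diagonal}
We now allow each diagonal entry to have its own vector $z$.

\begin{theorem}\label{th_diag}
For every $\epsilon>0$ there exists an integer $C_0$ with the following property. For every $M\ge2$ one can compute, in time $O(M^{C_0})$, integers $1\le E\le G\le M^{C_0}$ with $G=O(EM^\epsilon)$ and an identity
\begin{equation}\label{eq_diag}
\diag\Big(\sum_{v\in[M]}z_{e,v}w_v\Big)_{e\in[E]}=U(w)P(z)+Q(z)V(w).
\end{equation}
Here $U$ and $Q$ are $E\times G$ matrices, $P$ and $V$ are $G\times E$ matrices, and their entries are integer linear forms in the variables $w_v$ or $z_{e,v}$, as indicated.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop_power} with $\epsilon/2$. Let $C$, $K$ and $G'$ be the resulting constant, size and inner dimension, and let $U_j,P_i,Q_i,V_j$ be the coefficient matrices. For arbitrary $K\times K$ matrices $Z_1,\ldots,Z_M$ we have
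\begin{align}
I_K\otimes\sum_vw_vZ_v={}&\Big(\sum_jw_jU_j\otimes I_K\Big)\Big(\sum_iP_i\otimes Z_i\Big)\nonumber\\
&+\Big(\sum_iQ_i\otimes Z_i\Big)\Big(\sum_jw_jV_j\otimes I_K\Big),\label{eq_triangle}
\end{align}
with inner dimension $G=G'K=O(K^2M^{\epsilon/2})$.

By Theorem~\ref{th_SS}, take a Salem--Spencer set $\Gamma\subseteq[\lfloor K/4\rfloor]$ of size $\Omega(K^{1-\epsilon/(2C)})$. Let $e$ range over the pairs $(a,g)\in[\lfloor K/2\rfloor]\times\Gamma$. Their number is $E=\Omega(K^2M^{-\epsilon/2})$, so $G=O(EM^\epsilon)$, and also $E\le K^2\le G$. For each $e=(a,g)$ put the variable $z_{e,v}$ at position $(a+2g,a+g)$ of $Z_v$. These positions are distinct, and we fill the other positions with zeros. In (\ref{eq_triangle}) we keep, for each $e=(a,g)$, the row $(a,a+2g)$ and the column $(a,a+g)$.

Consider the entry of the left side in the row of $(a,g)$ and the column of $(a',g')$. It is zero unless $a=a'$ and $(a+2g,a+g')=(a''+2g'',a''+g'')$ for some pair $(a'',g'')$. These equations imply $g'+g''=2g$, so the three pairs coincide. The submatrix is thus the diagonal matrix in (\ref{eq_diag}).
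\end{proof}

Identity (\ref{eq_di_placeholder_removed}\ignorespaces) 
\end{document}
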